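\documentclass[reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}
\numberwithin{Theorem}{section}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Example}[Theorem]{Example}

\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\CP}{{\mathbb C}{\mathbb P}}
\newcommand{\CA}{{\mathcal A}}
\newcommand{\CR}{{\mathcal R}}
\newcommand{\HF}{\operatorname{HF}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\bx}{\bar{x}}
\newcommand{\by}{\bar{y}}
\newcommand{\nat}{\natural}
\newcommand{\eps}{\epsilon}

\begin{document}

\title[Universal Resonances for Hamiltonian Diffeomorphisms]
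{Universal Resonances for Perfect Hamiltonian Diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
  We prove that the mean indices of the fixed points of a perfect
  Hamiltonian diffeomorphism, counted with their Floer-homological
  multiplicities, add up to zero modulo twice the minimal Chern
  number. The manifold is only required to be closed and weakly
  monotone. This establishes a conjecture of Ginzburg and Kerman for
  all non-degenerate perfect diffeomorphisms and for all, possibly
  degenerate, pseudo-rotations of $\CP^n$. We also show that the
  Floquet multipliers cancel in pairs like the weights of a circle
  action, that ghost pseudo-rotations do not exist, and that every
  pseudo-rotation of $\CP^n$ has the same actions and indices, in all
  periods, as a true rotation.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction and main results}
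\label{sec:main}

\subsection{Introduction}
\label{sec:intro}

This paper concerns the fixed points of Hamiltonian diffeomorphisms
with finitely many periodic orbits. The model examples are generic
elements of Hamiltonian torus actions with isolated fixed points,
although the conjugation method of \cite{AK} produces others with very
different dynamics. Ginzburg and Kerman showed in \cite{GK} that, when
the minimal Chern number $N$ exceeds half the dimension, the mean
indices $\Delta_i\in\R/2N\Z$ of the fixed points of such a map are
linearly dependent over $\Z$. Their argument does not identify the
dependence, and they conjectured that one always has $\sum\Delta_i=0$.

The conjecture holds for torus actions (Karshon; see \cite{GK}) and on
the two-sphere (see \cite{CKRTZ,GG:PRvR}). The best further result
known to us is due to Ginzburg and G\"urel, \cite{GG:PRvR}. They proved
it for strongly non-degenerate pseudo-rotations of $\CP^2$, apart from
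a hypothetical class of \emph{ghost pseudo-rotations} which the
available restrictions on actions and indices do not exclude.

Here we prove the relation in all dimensions and for all $N$, each
fixed point being counted with the rank of its local Floer homology.
This rank is equal to one for a non-degenerate point and for every
fixed point of a pseudo-rotation of $\CP^n$. The relation comes from a
finer identity involving all iterates, which also controls the
individual Floquet multipliers.

The main tool is Seidel's equivariant pair-of-pants product,
\cite{Se}. It has been applied to maps with finitely many periodic
orbits by Shelukhin, \cite{Sh:HZ,Sh:PR}, by \c{C}ineli, Ginzburg and
G\"urel, \cite{CGG:Steenrod,CGG:HZ}, and most recently in \cite{BSWX}.
From these works we borrow the growth of bars under iteration and the
idea of reading the local product off the grading. The new ingredient
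is the \emph{determinant} of the product. Its leading term is a power
of the equivariant parameter, and the exponent is a sum of index
defects over all fixed points. Once the bars are long, continuation
maps cannot change this exponent, and the resonance follows by
comparing two consecutive iterates.

\subsection{Resonances for perfect diffeomorphisms}
\label{sec:res}

Throughout the paper, $(M^{2n},\omega)$ is a closed weakly monotone
symplectic manifold with minimal Chern number $N$. The value
$N=\infty$ is allowed, and then $2N\Z$ stands for the zero group. We
fix a Hamiltonian $H$ and regard $\varphi=\varphi_H$ as an element of
the universal covering of the group of Hamiltonian diffeomorphisms.
Only contractible orbits are considered. We call $\varphi$
\emph{perfect} if it has finitely many one-periodic orbits
$x_1,\ldots,x_m$ and all its periodic orbits are iterates of these. A
map with finitely many periodic orbits has a perfect iterate.

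A bar indicates a capping. The mean index of $\bx_i$ is denoted by
$\Delta(\bx_i)\in\R$, and its class in $\R/2N\Z$ by $\Delta_i$. The
Conley--Zehnder index $\mu$ is normalized to be $n$ at a non-degenerate
maximum of a $C^2$-small autonomous Hamiltonian. The
\emph{multiplicity} of $x_i$ is
$$
b_i=\dim \HF(x_i),
$$
where $\HF(x_i)$ is the local Floer homology over $\F=\Z_2$; see
\cite{GG:gap}.

\begin{Theorem}
\label{thm:res}
For every perfect Hamiltonian diffeomorphism of $M$,
$$
b_1\Delta_1+\ldots+b_m\Delta_m=0 \mod 2N.
$$
In particular, $\sum\Delta_i=0\mod 2N$ when the fixed points are
non-degenerate.
\end{Theorem}

\begin{Remark}
  Since $\sum b_i\geq\dim H_*(M;\F)$, this relation is never trivial.
  Thus the group $\CR\subset\Z^m$ of integer relations among the
  $\Delta_i$ is non-zero for every $N$. If $\CR$ has rank one, it is
  generated by a positive multiple of $(b_1,\ldots,b_m)$. For
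  $n+1\leq N<\infty$, the non-vanishing of $\CR$ and the
  non-negativity of its generator were proved in \cite[Theorem
  1.1]{GK}.
\end{Remark}

Let us turn to the Floquet multipliers, i.e., the eigenvalues of
$D\varphi$ at a fixed point $x$. The unit eigenvalues other than
$\pm1$ come in conjugate pairs, and one member of each pair is of the
first Krein kind; see \cite{Lo,SZ}. Write the eigenvalues of the first
kind as $e^{2\pi\sqrt{-1}\theta}$ with $\theta\in\R/\Z$, and call these
$\theta$, listed with multiplicity, the \emph{angles} of $x$. Our sign
convention is that the angles are small and positive at a maximum as
above. The \emph{signature} $s_\theta(x)$ is the number of times
$\theta$ occurs among the angles minus the number of times $-\theta$
does. Recall that $\varphi$ is \emph{strongly non-degenerate} if all
its iterates are non-degenerate.

\begin{Theorem}
\label{thm:floquet}
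Let $\varphi$ be perfect.
\begin{itemize}
\item[(i)] Assume either that $b_i\leq 1$ for all $i$, or that no
  Floquet multiplier is a root of unity other than $1$. Then, for every
  irrational $\theta$,
$$
\sum_i b_i\, s_\theta(x_i)=0.
$$
\item[(ii)] If $\varphi$ is strongly non-degenerate, then for all
  $k\geq 1$ and any cappings
$$
\sum_i\mu(\bx_i^k)=k\sum_i\Delta(\bx_i).
$$
\end{itemize}
\end{Theorem}

Note that the second alternative in (i) can always be arranged by
passing to an iterate.

\begin{Example}
  For a circle action with isolated fixed points, a weight $w$ occurs,
  over all fixed points together, exactly as often as $-w$; see
  \cite{Ha}. Assertion (i) says that this symmetry survives when there
  is no action, but only a perfect map.
\end{Example}

\begin{Example}
\label{ex:ghost}
A ghost pseudo-rotation is, by definition, a strongly non-degenerate
pseudo-rotation of $\CP^2$ whose three fixed points have angles
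$(\theta,\theta)$, $(\theta,-2\theta)$ and $(-2\theta,-2\theta)$; see
\cite{GG:PRvR}. Here $\theta$ is irrational and
$\sum s_\theta(x_i)=3$. Hence ghost pseudo-rotations do not exist.
\end{Example}

\subsection{Resonances for projective spaces}
\label{sec:CPn}

We view $\CP^n$ as the quotient of the unit sphere in $\C^{n+1}$, so
that a line has area $\pi$ and $N=n+1$. A \emph{pseudo-rotation} is a
Hamiltonian diffeomorphism of $\CP^n$ with exactly $n+1$ periodic
points.

Let $\varphi$ be any perfect Hamiltonian diffeomorphism of $\CP^n$. As
we recall in Section \ref{sec:pf-CPn}, it follows from
\cite{GG:gaps,Sh:HZ} that exactly $n+1$ fixed points $x_0,\ldots,x_n$
have non-zero multiplicity. For a pseudo-rotation these are all the
fixed points. We will see that $\HF(\bx_i^k)$ is one-dimensional for
every $k$. Its degree is denoted by $\mu(\bx_i^k)$, which agrees with
the Conley--Zehnder index in the non-degenerate case. The points can be
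numbered and capped so that $\mu(\bx_i)=2i-n$. Set
$$
a_i=\frac{\Delta(\bx_i)}{2(n+1)}.
$$
Let $\by_0,\ldots,\by_n$ be the coordinate axes, regarded as trivially
capped orbits of the rotation generated by $\pi\sum a_i|z_i|^2$.

\begin{Theorem}
\label{thm:CPn}
Let $\varphi$ be a perfect Hamiltonian diffeomorphism of $\CP^n$.
\begin{itemize}
\item[(i)] We have $\sum a_i=0$, and $a_i-a_j$ is irrational for
  $i\neq j$.
\item[(ii)] For all $k\geq1$, the orbits $\bx_i^k$ and $\by_i^k$ have
  the same index $\mu$, the same mean index and, once a constant is
  added to $H$, the same action. Moreover,
  $s_\theta(x_i)=s_\theta(y_i)$ for all irrational $\theta$.
\item[(iii)] Fix $i$ and assume that $a_j+a_l-2a_i\notin\Z$ for all
  $j,l\neq i$. Then the linearized flows along $\bx_i$ and $\by_i$ are
  conjugate in the universal covering of $\Sp(2n)$. In particular,
  $x_i$ is elliptic and all its iterates are non-degenerate. The
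  assumption is satisfied for at least two values of $i$.
\end{itemize}
\end{Theorem}

In the language of \cite{GG:PRvR}, assertion (i) says that every
pseudo-rotation is \emph{balanced}. It is conjectured there that the
fixed point data of a pseudo-rotation always match those of a rotation.
For $n>2$, the multipliers are matched in \cite{GG:PRvR} assuming that
$\varphi$ is balanced and strongly non-degenerate and that the
multipliers of the rotation are pairwise distinct. Neither of the first
two assumptions is needed in Theorem \ref{thm:CPn}.

\begin{Remark}
  Two questions are left open. First, we do not prove the relation
  $\sum\Delta_i=0$ without weights when some $b_i\neq1$. We know of no
  perfect map with such a fixed point. On $\CP^n$ it would be an extra
  fixed point with zero local Floer homology, whose existence would
  contradict the Hofer--Zehnder conjecture in the form stated in
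  \cite{GK}. Second, when $a_j+a_l-2a_i\in\Z$, two angles of $y_i$
  cancel in the signature, and we do not determine the corresponding
  multipliers of $x_i$.
\end{Remark}

\section{Preliminaries}
\label{sec:prelim}

From now on, $\varphi$ is perfect.

\subsection{Local Floer homology of iterates}
\label{sec:local}

For $k\geq 1$, set $b_i(k)=\dim\HF(x_i^k)$ and
$$
\Theta_i(k)=\sum_{j\in\Z}\big(j-k\Delta(\bx_i)\big)\dim\HF_j(\bx_i^k).
$$
The latter number is independent of the capping. Let $b(k)=\sum b_i(k)$
and $\Theta(k)=\sum\Theta_i(k)$. Since $\HF_j(\bx_i^k)=0$ unless
$|j-k\Delta(\bx_i)|\leq n$, see \cite{GG:gap}, we have
\begin{equation}
\label{eq:bound}
|\Theta(k)|\leq n\,b(k).
\end{equation}
For $j\in\Z/2N\Z$, denote by $r_j(k)$ the dimension of the degree $j$
part of $\bigoplus_i\HF(x_i^k)$. Directly from the definitions,
\begin{equation}
\label{eq:mod}
k\sum_i b_i(k)\Delta_i=\sum_j j\,r_j(k)-\Theta(k) \mod 2N.
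\end{equation}

Let $k_0$ be the least common multiple of the orders of all roots of
unity among the Floquet multipliers ($k_0=1$ if there are none), and
let $d=\gcd(k,k_0)$. A multiplier $\lambda$ with $\lambda^k=1$ also
satisfies $\lambda^d=1$, i.e., $x_i^k$ is an admissible iterate of
$x_i^d$. By \cite[Theorem 1.1]{GG:gap}, $\HF(\bx_i^k)$ is then
isomorphic to $\HF(\bx_i^d)$ up to a shift of degree. Therefore,
\begin{itemize}
\item[(L1)] $b_i(k)$ is a $k_0$-periodic function of $k$.
\end{itemize}

In Section \ref{sec:floquet} we will also need the value of the shift.
Let $\sigma$ be the odd function on $\R/\Z$ given by $\sigma(0)=0$ and
$\sigma(t)=1-2t$ for $0<t<1$, and set
$$
\delta_i(k)=\sum\sigma(k\theta),
$$
where $\theta$ runs through the angles of $x_i$. When $x_i^k$ is
non-degenerate, the iteration formula for the index (see \cite{Lo})
reads $\mu(\bx_i^k)=k\Delta(\bx_i)+\delta_i(k)$, so that
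$\Theta_i(k)=\delta_i(k)$. In general, the proof of \cite[Theorem
1.1]{GG:gap} splits the germ into a non-degenerate factor, which
contributes to the shift the change of its Conley--Zehnder index, and a
totally degenerate factor, which contributes the change of its mean
index. Thus the shift is
$(k-d)\Delta(\bx_i)+\delta_i(k)-\delta_i(d)$, and
\begin{itemize}
\item[(L2)] $\Theta_i(k)-b_i(k)\delta_i(k)$ is a $k_0$-periodic
  function of $k$.
\end{itemize}

\subsection{The equivariant pair-of-pants product}
\label{sec:floer}

Let $\Lambda$ be the ring of series $\sum c_jT^{\lambda_j}$ with
$c_j\in\F$ and $0\leq\lambda_j\to\infty$. The least exponent is a
valuation on $\Lambda$, denoted by $v$. For $0<L<\infty$, set
$\Lambda_L=\Lambda/T^L\Lambda$ and
$\Lambda_L((h))=\Lambda_L[[h]][h^{-1}]$. By \emph{setting $T=0$} we
mean the change of coefficients $\Lambda\to\F$ or
$\Lambda[[h]]\to\F[[h]]$.

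A \emph{complex} is a finitely generated free module with a linear
differential. For a complex $(C,d)$ over $\Lambda$, $\Lambda_L$ or
$\F$, put
$$
B(C)=(C\otimes C)[[h]],\qquad
D=d\otimes1+1\otimes d+h(1+\iota),
$$
where $\iota$ interchanges the factors.

All Hamiltonians are taken to vanish for $t$ near integers. We write
$K^{\nat k}(t,\cdot)=kK(kt,\cdot)$, and we let
$(K\# G)_t=K_t+G_t\circ(\varphi_K^t)^{-1}$ for $0\leq t\leq 1$. Suppose
that $K$ generates $\varphi^k$ in the universal covering. Choose a
$C^2$-small perturbation $\tilde K$ such that $\tilde K$ and
$\tilde K^{\nat2}$ are non-degenerate. Their orbits cluster around the
orbits $x_i^k$ and $x_i^{2k}$. In all counts below, a solution of a
Floer equation enters with weight $T^A$. Here $A$ is the total action
of the inputs minus the action of the output, the cappings are matched
by the solution, and each capped orbit is assigned the action of the
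nearby \emph{unperturbed} orbit. By the crossing energy estimate, there
is $\eps>0$ such that a solution contributing to (F1)--(F3) either stays
near one orbit and has $A=0$, or has $A\geq\eps$. We use the following
standard facts.

\begin{itemize}
\item[(F1)] The Floer complex $C(K)$ is a $\Z/2N\Z$-graded complex over
  $\Lambda$, whose homotopy type is independent of the auxiliary
  choices. Modulo $T^\eps$, it is obtained by extension of scalars from
  $\bigoplus C_i$, where $C_i$ is the local Floer complex of $x_i^k$
  over $\F$.

\item[(F2)] The $\Z_2$-equivariant Floer complex $E(K)$ of $K^{\nat2}$
  is a complex over $\Lambda[[h]]$ which turns into $C(K^{\nat2})$ at
  $h=0$. Modulo $T^\eps$, it is obtained by extension of scalars from
  $\bigoplus E_i$, where $E_i$ is the local equivariant complex of
  $x_i^{2k}$ over $\F[[h]]$. A capping of $x_i$ makes $C_i$ and $E_i$
  graded by $\Z$, with $\deg h=-1$.

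\item[(F3)] The equivariant product is a $\Lambda[[h]]$-linear chain
  map $P\colon B(C(K))\to E(K)$. Modulo $T^\eps$, it vanishes on
  $C_i\otimes C_j$ for $i\neq j$ and is given by local products
  $P_i\colon B(C_i)\to E_i$. Each $P_i$ has degree $-n$ and becomes a
  quasi-isomorphism when $h$ is inverted.

\item[(F4)] Let $K'$ generate $\varphi^{k'}$ and let $c>\max|K-K'|$.
  For sufficiently small perturbations, there are chain maps
$$
f\colon C(K)\rightleftarrows C(K')\,\colon\! g,\qquad
F\colon E(K)\rightleftarrows E(K')\,\colon\! G
$$
  such that $f$ and $g$ preserve the grading and
$$
gf\simeq T^{2c},\qquad GF\simeq T^{4c},\qquad
FP\simeq P'(f\otimes f).
$$
  Here $P'$ is the product for $K'$. All these maps and homotopies are
  defined over $\Lambda$ or $\Lambda[[h]]$.
\end{itemize}

The product and its local invertibility are due to Seidel, \cite{Se};
isolated degenerate orbits and the crossing energy estimate are treated
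in \cite{ShZ}. For monotone manifolds we refer to
\cite{Sh:HZ,Sh:PR,Wi}, and for weakly monotone ones to \cite{AL,Su}. A
construction covering all primes and all closed symplectic manifolds is
given in \cite[Theorems I--K]{BX} and \cite[Sections 2 and 3]{BSWX}.
Weak monotonicity plays no role in this paper beyond (F1)--(F4).

Let us explain the exponents in (F4). The maps $f,g$ are the
continuation maps along the linear homotopy multiplied by $T^c$, and
$F,G$ are the equivariant continuation maps multiplied by $T^{2c}$. By
the energy identity, a continuation solution has $A>-c$ on the cylinder
and $A>-2c$ on its double cover, so no negative powers of $T$ remain.
The first two homotopies count solutions for data which go from $K$
towards $K'$ and return, and so $A>-2c$ and $A>-4c$, respectively. For
the third, one pulls the continuation data back to the pair of pants,
viewed as a branched double cover of the cylinder, and slides the
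branch point from one end to the other. Here $A>-2c$ throughout.

\subsection{Algebraic lemmas}
\label{sec:algebra}

A complex over a local ring is \emph{minimal} if its differential
vanishes modulo the maximal ideal. Canceling invertible entries of the
differential one at a time, we can write any complex as the sum of a
contractible complex and a minimal one, its \emph{minimal model}. By
Nakayama's lemma, the minimal model is determined up to isomorphism by
the homotopy type. If the complex is graded, so is its minimal model.

Over $\Lambda$, every complex is a sum of complexes of rank one and of
\emph{bars}, i.e., complexes with basis $u,w$ and $du=T^\beta w$,
$\beta\geq0$; see \cite{UZ}. Let $\ell\in(0,\infty]$ be the least
positive length $\beta$, with $\ell=\infty$ if there is none. The
differential of the minimal model is divisible by $T^L$ exactly when
$L\leq\ell$. For the complex $C(K)$ we denote this number by $\ell(K)$.
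By (F1), the minimal model of $C(K)$ has rank $r_j(k)$ in degree $j$
and total rank $b(k)$.

The first two lemmas are versions of well-known facts; cf.\
\cite{Se,ShZ}.

\begin{Lemma}
\label{lem:tate}
Let $C$ be a complex over $\Lambda$ with minimal model of rank $b$, and
let $L\leq2\ell$. Then $B(C)\otimes\Lambda_L((h))$ is homotopy
equivalent to a complex of rank $b$ with zero differential. If $C$ is a
complex over $\F$ and the cycles $z_q$ represent a basis of $H(C)$,
then the cycles $z_q\otimes z_q$ represent a basis of the homology of
$B(C)[h^{-1}]$.
\end{Lemma}

\begin{proof}
  Decompose $C$ into complexes of rank one and bars. For two distinct
  summands $C'$ and $C''$, the subcomplex spanned by
  $(C'\otimes C'')\oplus(C''\otimes C')$ is contracted by
  $h^{-1}p\iota$, where $p$ is the projection to the first term. So
  only the squares of the summands matter. A summand of rank one
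  contributes a complex of rank one. For a bar $du=T^\beta w$, the
  elements
$$
u\otimes w,\quad D(u\otimes w),\quad
y=u\otimes u+h^{-1}T^\beta u\otimes w,\quad w\otimes w
$$
form a basis, and $Dy=h^{-1}T^{2\beta}w\otimes w$. If $\beta=0$, the
square is contractible. If $\beta\geq\ell$, it is equivalent modulo
$T^L$ to a complex of rank two with zero differential. Over $\F$ the
same argument applies, with $\beta=0$ for all bars.
\end{proof}

\begin{Lemma}
\label{lem:square}
For a complex $C$ over $\Lambda_L$ or $\F$, the map
$[z]\mapsto[z\otimes z]$ from $H(C)$ to $H(B(C))$ is well defined, and
it becomes additive after multiplication by $h$.
\end{Lemma}

\begin{proof}
  For cycles $z,z'$ and a chain $u$, we have
\begin{align*}
(z+du)^{\otimes2}+z^{\otimes2}
&=D(z\otimes u+u\otimes z+u\otimes du+h\,u\otimes u),\\
h\big((z+z')^{\otimes2}+z^{\otimes2}+z'^{\otimes2}\big)
&=D(z\otimes z').\qedhere
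\end{align*}
\end{proof}

\begin{Lemma}
\label{lem:unit}
Let $X,Y\in\Lambda_L[[h]]$ and $XY=T^a$ with $a<L$. Then $X=T^\beta U$,
where $\beta\leq a$ and $U$ is a unit.
\end{Lemma}

\begin{proof}
  Lift $X$ and $Y$ to $\Lambda[[h]]$. Their product is $T^a$ times a
  unit, which we absorb into $Y$. For $\rho>0$, the Gauss valuation
  $v_\rho\big(\sum X_jh^j\big)=\min_j\big(v(X_j)+\rho j\big)$ is
  additive on products. Hence
$$
v_\rho(X)+v_\rho(Y)=a=v(X_0)+v(Y_0).
$$
Since $v_\rho(X)\leq v(X_0)$ and $v_\rho(Y)\leq v(Y_0)$, both are
equalities. Thus $v(X_j)\geq v(X_0)-\rho j$ for every $\rho>0$. It
follows that all $X_j$ are divisible by $T^\beta$ with $\beta=v(X_0)$,
and the constant term of $T^{-\beta}X$ is invertible.
\end{proof}

\section{The universal resonance: the proof of Theorem \ref{thm:res}}
\label{sec:proof}

\subsection{Multiplicities and the shortest bar}
\label{sec:bars}

The inequalities in the next lemma are known; see \cite{CG,ShZ} for the
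first one and \cite{CGG:HZ,Sh:HZ} for the growth of bars. We include
the proof because we need the assertion about $E(K)$.

\begin{Lemma}
\label{lem:double}
Let $K$ generate $\varphi^k$. Then $b_i(k)\leq b_i(2k)$ for all $i$. If
$b(k)=b(2k)$, then
\begin{itemize}
\item[(a)] $H(E_i)$ is free over $\F[[h]]$, and it reduces to
  $\HF(\bx_i^{2k})$ at $h=0$;
\item[(b)] the differential of the minimal model of $E(K)$ is divisible
  by $T^L$ for every finite $L\leq2\ell(K)$;
\item[(c)] $\ell(K^{\nat2})\geq2\ell(K)$.
\end{itemize}
\end{Lemma}

\begin{proof}
  The minimal model of $E_i$ has rank $b_i(2k)$. By (F3) and Lemma
  \ref{lem:tate}, its homology has dimension $b_i(k)$ once $h$ is
  inverted. Hence $b_i(k)\leq b_i(2k)$, and equality forces the
  differential of this minimal model to vanish. This gives (a).

  To prove (b), extend scalars to $R=\Lambda_L((h))$. We may assume
  that $\eps\leq L$. Modulo $T^\eps$, the map $P$ comes from a
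  quasi-isomorphism over the field $\F((h))$, by (F3) and the proof of
  Lemma \ref{lem:tate}. So its cone is contractible modulo $T^\eps$.
  Lift a contraction to a map $\kappa$ over $R$. Then
  $d\kappa+\kappa d$ is null-homotopic, and it is invertible because
  $T^\eps$ is nilpotent. Thus the cone is contractible, and $P$ is a
  homotopy equivalence over $R$.

  Let $(E',d')$ be the minimal model of $E(K)$; it has rank
  $b(2k)=b(k)$. By Lemma \ref{lem:tate}, $E'\otimes R$ is homotopy
  equivalent to a complex $Z$ of the same rank with zero differential.
  The composition $Z\to E'\otimes R\to Z$ is homotopic, and therefore
  equal, to the identity. A square matrix with a left inverse is
  invertible, so the chain map $Z\to E'\otimes R$ is onto. Hence $d'=0$
  over $R$. As $\Lambda_L[[h]]\subset R$, this proves (b).

  Finally, at $h=0$ the complex $E'$ becomes the minimal model of
  $C(K^{\nat2})$, and (c) follows.
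\end{proof}

\begin{Lemma}
\label{lem:stable}
Let $K$ and $K'$ generate $\varphi^k$ and $\varphi^{k'}$. Assume that
$c>\max|K-K'|$ and $\ell(K)>2c$. Then $r_j(k)\leq r_j(k')$ for all $j$.
If in addition $b(k)=b(k')$, then $\ell(K')\geq\ell(K)-2c$.
\end{Lemma}

\begin{proof}
  Transfer the maps $f$ and $g$ from (F4) to the minimal models, and
  denote the differentials there by $d$ and $d'$. We have
  $gf=T^{2c}+d\kappa+\kappa d$ for some $\kappa$. Since $\ell(K)>2c$,
  this equals $T^{2c}U$ with $U$ invertible. So $f$ is injective, which
  proves the first assertion. If the ranks are equal, then also
  $fU^{-1}g=T^{2c}$. Hence $T^{2c}d'=f\,d\,U^{-1}g$, and the second
  assertion follows.
\end{proof}

We will apply this lemma to $K$ and
\begin{equation}
\label{eq:neighbor}
K'=K\#H\#\cdots\#H \quad\text{($q$ copies of $H$)}.
\end{equation}
This Hamiltonian generates $\varphi^{k+q}$, and
$\max|K-K'|\leq q\max|H|$ regardless of $k$.

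\begin{Proposition}
\label{prop:const}
The number $b=b(k)$ is independent of $k$, and $b_i(2k)=b_i(k)$ for all
$i$ and $k$. If $b_i\leq1$ for all $i$, then $b_i(k)=b_i$ for all $i$
and $k$.
\end{Proposition}

\begin{proof}
  Fix $k$ and $k'$. By Lemma \ref{lem:double} and (L1), the sequence
  $b(2^sk)$ is non-decreasing and bounded, hence eventually constant.
  By Lemma \ref{lem:double}(c), $\ell(H^{\nat2^sk})\to\infty$. Take $s$
  large, and choose $0\leq q<k_0$ with $2^sk+q\equiv k'\mod k_0$. By
  (L1) and Lemma \ref{lem:stable} applied to \eqref{eq:neighbor},
$$
b(k')=b(2^sk+q)\geq b(2^sk)\geq b(k).
$$
As $k$ and $k'$ are arbitrary, $b(k)$ is constant. The inequalities
$b_i(k)\leq b_i(2k)$ must then be equalities.

For the last assertion, it suffices to pass from $k$ to $pk$, where $p$
is a prime. The Euler characteristic of $\HF(x_i^k)$ is, up to sign,
the fixed point index of $\varphi^k$ at $x_i$. If $b_i(k)=1$, this
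index is $\pm1$. The index of $\varphi^{pk}$ at $x_i$ is congruent to
it modulo $p$, see \cite{Do}, and hence is non-zero. Thus
$b_i(pk)\geq b_i(k)$ for all $i$, and equality holds because the sums
agree.
\end{proof}

In particular, assertions (a)--(c) of Lemma \ref{lem:double} hold for
every $K$ generating an iterate of $\varphi$.

\subsection{The determinant of the product}
\label{sec:det}

Let $K$ generate $\varphi^k$, and fix a finite $L$ with
$0<L\leq\ell(K)$. Set
$$
V=H\big(C(K)\otimes\Lambda_L\big),\qquad
W=H\big(E(K)\otimes\Lambda_L[[h]]\big).
$$
The differentials of both minimal models vanish modulo $T^L$.
Therefore $V$ and $W$ are free of rank $b$ over $\Lambda_L$ and
$\Lambda_L[[h]]$, respectively. Setting $T=0$ turns them into
$\bigoplus\HF(x_i^k)$ and $\bigoplus H(E_i)$.

Define $\wp\colon V\to W$ by $\wp[z]=[P(z\otimes z)]$. Since
multiplication by $h$ is injective on $W$, Lemma \ref{lem:square} shows
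that $\wp$ is additive. Clearly, $\wp(a[z])=a^2\wp[z]$ for
$a\in\Lambda_L$. Let $\Pi$ be the matrix whose columns are the images
of a basis of $V$, written in a basis of $W$. A change of bases
multiplies $\det\Pi\in\Lambda_L[[h]]$ by a unit.

\begin{Lemma}
\label{lem:det}
At $T=0$, the determinant $\det\Pi$ is a unit of $\F[[h]]$ times
$h^{e(k)}$, where
$$
e(k)=\Theta(2k)-2\Theta(k)+nb.
$$
\end{Lemma}

\begin{proof}
  At $T=0$, the map $\wp$ is the direct sum of the maps
  $\HF(\bx_i^k)\to H(E_i)$ induced by $P_i$. Fix $i$. Choose a
  homogeneous basis of $\HF(\bx_i^k)$, with degrees $\mu_q$, and a
  homogeneous basis of $H(E_i)$, with degrees $\nu_p$. By Lemma
  \ref{lem:double}(a), the $\nu_p$ are the degrees of a basis of
  $\HF(\bx_i^{2k})$.

  The image of the $q$th basis vector has degree $2\mu_q-n$. So the
  $(p,q)$ entry of the $i$th block is either zero or
  $h^{\nu_p-2\mu_q+n}$. Every non-zero term in the determinant of this
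  block is thus the same power of $h$, with exponent
$$
\sum\nu_p-2\sum\mu_q+nb_i(k)=\Theta_i(2k)-2\Theta_i(k)+nb_i(k).
$$
The mean indices cancel here because $b_i(2k)=b_i(k)$. The determinant
of the block is non-zero by (F3) and Lemma \ref{lem:tate}. It remains
to sum over $i$.
\end{proof}

\begin{Proposition}
\label{prop:key}
Let $K$ and $K'$ generate $\varphi^k$ and $\varphi^{k'}$. Assume that
$c>\max|K-K'|$ and $\ell(K)>(4b+2)c$. Then $r_j(k)=r_j(k')$ for all
$j$, and
$$
\Theta(k)=\Theta(k').
$$
\end{Proposition}

\begin{proof}
  Since $b(k)=b(k')$, Lemma \ref{lem:stable} gives $r_j(k)=r_j(k')$ and
  $\ell(K')>4bc$. Choose a finite $L$ with
$$
4bc<L\leq\min\{\ell(K),\ell(K')\},
$$
and let $\Pi$ and $\Pi'$ be the matrices associated with $K$ and $K'$.
We use the letters $f,g,F,G$ also for the $b\times b$ matrices of the
maps induced in homology modulo $T^L$. By (F4),
$$
gf=T^{2c},\qquad GF=T^{4c},\qquad F\,\Pi=\Pi'f^{(2)},
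$$
where $f^{(2)}$ is obtained from $f$ by squaring every entry. In
characteristic two, $\det f^{(2)}=(\det f)^2$.

From the first identity, $\det f=T^\alpha u$, where $\alpha\leq2bc$ and
$u\in\Lambda_L$ is a unit. From the second and Lemma \ref{lem:unit},
$\det F=T^\beta U$, where $\beta\leq4bc$ and $U\in\Lambda_L[[h]]$ is a
unit. The third identity now yields
$$
T^\beta\,U\det\Pi=T^{2\alpha}\,u^2\det\Pi'.
$$
Both $\beta$ and $2\alpha$ are less than $L$. By Lemma \ref{lem:det},
neither $U\det\Pi$ nor $u^2\det\Pi'$ vanishes at $T=0$. Hence
$\beta=2\alpha$, and these two elements agree at $T=0$. Comparing their
orders in $h$, we obtain $e(k)=e(k')$, i.e.,
\begin{equation}
\label{eq:double}
\Theta(2k)-\Theta(2k')=2\big(\Theta(k)-\Theta(k')\big).
\end{equation}

By Lemma \ref{lem:double}(c), the hypotheses of the proposition remain
valid when $K$, $K'$ and $c$ are replaced by $K^{\nat2}$, $K'^{\nat2}$
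and $2c$. So \eqref{eq:double} can be iterated:
$$
\Theta(2^sk)-\Theta(2^sk')=2^s\big(\Theta(k)-\Theta(k')\big)
\quad\text{for all } s\geq0.
$$
The left-hand side is bounded by $2nb$ in absolute value, by
\eqref{eq:bound}. Therefore $\Theta(k)=\Theta(k')$.
\end{proof}

\begin{Corollary}
\label{cor:interval}
There are arbitrarily long intervals of positive integers on each of
which $\Theta$ and all $r_j$ are constant.
\end{Corollary}

\begin{proof}
  We have $\ell(H^{\nat2^s})\geq2^s\ell(H)\to\infty$. Given $Q$, take
  $s$ large and apply Proposition \ref{prop:key} to $K=H^{\nat2^s}$ and
  the Hamiltonians \eqref{eq:neighbor} with $0\leq q\leq Q$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:res}}

By Corollary \ref{cor:interval}, there is $k\equiv1\mod k_0$ such that
the right-hand side of \eqref{eq:mod} takes the same value at $k$ and
at $k+1$. By (L1) and Proposition \ref{prop:const},
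$$
b_i(k)=b_i(1)=b_i,\qquad b_i(k+1)=b_i(2)=b_i.
$$
Thus $k\sum b_i\Delta_i=(k+1)\sum b_i\Delta_i\mod 2N$, and the theorem
follows. \qed

\section{Floquet multipliers: the proofs of Theorems
  \ref{thm:floquet} and \ref{thm:CPn}}
\label{sec:floquet}

\subsection{Recovering signatures from indices}

It is shown in \cite{GG:PRvR} that the index sequence of a strongly
non-degenerate path determines its signatures. We need a variant of
this fact allowing for periodic errors.

\begin{Lemma}
\label{lem:fourier}
Let $\Omega\subset\R/\Z$ be a finite set of irrational points
containing no pair $\{\theta,-\theta\}$. Let
$$
\psi(k)=\sum_{\theta\in\Omega}c_\theta\,\sigma(k\theta)+p(k),
$$
where $c_\theta\in\R$ and the sequence $p$ is periodic. If there are
arbitrarily long intervals of integers on each of which $\psi$ is
constant, then $c_\theta=0$ for all $\theta\in\Omega$.
\end{Lemma}

\begin{proof}
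  Discard the points with $c_\theta=0$, and suppose that
  $\Omega\neq\emptyset$. Some $\theta_0\in\Omega$ is not of the form
  $q\theta$ with $\theta\in\Omega$ and $|q|\geq2$. Otherwise, since
  $\Omega$ is finite, we would find $\theta\in\Omega$ with
  $\theta=q\theta$ and $|q|\geq2$, and this $\theta$ would be rational.

  Average $\psi(k)e^{-2\pi\sqrt{-1}k\theta_0}$ over the given intervals,
  letting their length go to infinity. The limit is zero, for $\psi$ is
  bounded and constant on each interval.

  Let us now compute the limit term by term. The sequence $p$
  contributes zero, as $\theta_0$ is irrational. The contribution of
  $\sigma(k\theta)$ is the Fourier coefficient $\hat\sigma(q)$ if
  $\theta_0=q\theta$, and zero if there is no such $q$. Indeed, this is
  clear for a trigonometric polynomial in place of $\sigma$. It extends
  to $\sigma$ by approximation in $L^1$, because averages of a Riemann
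  integrable function along an irrational rotation converge to its
  integral uniformly in the starting point. By the choice of $\theta_0$,
  the limit is therefore
  $c_{\theta_0}\hat\sigma(1)=c_{\theta_0}/(\pi\sqrt{-1})\neq0$. This is
  a contradiction.
\end{proof}

Let $\Omega$ contain exactly one point from each pair
$\{\theta,-\theta\}$ in some finite symmetric set of irrational points
that includes all irrational angles of $x_i$. Since $\sigma$ is odd,
\begin{equation}
\label{eq:delta}
\delta_i(k)=\sum_{\theta\in\Omega}s_\theta(x_i)\,\sigma(k\theta)+p_i(k),
\end{equation}
where the periodic sequence $p_i$ collects the rational angles.

\subsection{Proof of Theorem \ref{thm:floquet}}

Under either hypothesis of (i), we have $b_i(k)=b_i$ for all $k$. This
is Proposition \ref{prop:const} in the first case, and (L1) with
$k_0=1$ in the second. Choose one set $\Omega$ for all fixed points. By
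(L2) and \eqref{eq:delta},
$$
\Theta(k)=\sum_{\theta\in\Omega}
\Big(\sum_i b_i\,s_\theta(x_i)\Big)\sigma(k\theta)+p(k)
$$
with $p$ periodic. Assertion (i) follows from Corollary
\ref{cor:interval} and Lemma \ref{lem:fourier}.

When $\varphi$ is strongly non-degenerate, $\Theta_i=\delta_i$ and all
angles are irrational, so that $p=0$. Thus $\Theta(k)=0$ for all $k$,
which is assertion (ii). \qed

\subsection{Proof of Theorem \ref{thm:CPn}}
\label{sec:pf-CPn}

\subsubsection{Ordering of the orbits}

We begin with known facts; cf.\ \cite{GG:gaps,GG:PR,GG:PRvR}. By
Shelukhin's theorem, \cite{Sh:HZ}, a Hamiltonian diffeomorphism of
$\CP^n$ with finitely many periodic points has total multiplicity
$b=n+1$.

Let $c_l$ be the spectral invariant of $\varphi^k$ associated with the
generator of Floer homology in degree $2l-n$. Then
$c_{l+n+1}=c_l+\pi$. Moreover, $c_l$ is the action of a capped orbit
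whose local Floer homology is non-zero in degree $2l-n$. Since the
orbits are isolated, the Lusternik--Schnirelmann inequality of
\cite{GG:gaps} gives $c_l<c_{l+1}$. Hence the orbits corresponding to
$l=0,\ldots,n$ are geometrically distinct. As $b=n+1$, they have
multiplicity one, and all other orbits have multiplicity zero. By
Proposition \ref{prop:const}, they are the iterates of the same points
$x_0,\ldots,x_n$ for every $k$. We conclude that
\begin{itemize}
\item[$(*)$] for every $k$, the index $\mu$ is a bijection from the set
  of all cappings of $x_0^k,\ldots,x_n^k$ onto $n+2\Z$, and the action
  is a strictly increasing function of $\mu$.
\end{itemize}

Denote the action by $\CA$. The quantity
$\CA(\bx)-\pi\Delta(\bx)/(2n+2)$ is independent of the capping and
homogeneous under iteration. The capped $k$-periodic orbits with
$|\mu|\leq n$ have actions in an interval of length $\pi$ and mean
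indices in $[-2n,2n]$. Letting $k\to\infty$, we see that this quantity
takes the same value on $x_0,\ldots,x_n$. Adding a constant to $H$, we
may thus assume that $\CA(\bx_i)=\pi a_i$. The cappings of $x_i^k$ then
have actions $\pi(ka_i+\Z)$.

\subsubsection{Proof of (i)}

By $(*)$, $k(a_i-a_j)\notin\Z$ for $i\neq j$ and all $k\geq 1$. So
$a_i-a_j$ is irrational.

Since $b$ is equal to the rank of the Floer homology of $\CP^n$, the
minimal models have zero differential, i.e., $\ell(K)=\infty$ for every
$K$ generating an iterate of $\varphi$. By Proposition \ref{prop:key},
$\Theta(k)$ is independent of $k$.

To find its value, take $0<\eta<1$. Choose $k$ such that $k\Delta_i$ is
within $\eta$ of $0$ in $\R/2N\Z$ for $i=0,\ldots,n$. Cap the orbits
$x_i^k$ so that their mean indices lie in $(-\eta,\eta)$. Their indices
$\mu$ then lie in $[-n,n]$. By $(*)$, these indices are
$-n,-n+2,\ldots,n$ in some order, and so they add up to zero. Hence
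$|\Theta(k)|\leq(n+1)\eta$. As $\eta$ is arbitrary, $\Theta=0$. In
other words,
\begin{equation}
\label{eq:sum}
\sum_{i=0}^n\mu(\bx_i^k)=2(n+1)k\sum_{i=0}^n a_i
\quad\text{for all } k\geq1.
\end{equation}
For $k=1$, the left-hand side is $\sum(2i-n)=0$. This proves (i).

\subsubsection{Proof of (ii)}

The linearized flow at $y_i$ is the direct sum of planar rotations with
angles $a_i-a_l$, $l\neq i$. Hence $\CA(\by_i)=\pi a_i$,
$\Delta(\by_i)=2\sum_l(a_i-a_l)=2(n+1)a_i$, and
$$
\mu(\by_i^k)=n+2\sum_{l=0}^n\lfloor k(a_i-a_l)\rfloor.
$$
So the actions and the mean indices agree.

The function $t\mapsto\sum_l\lfloor t-ka_l\rfloor$ jumps by one at each
point of $\bigcup_l(ka_l+\Z)$ and is constant between these points. By
$(*)$, the index increases by two from each of these points to the
next. Therefore $\mu(\bx_i^k)-\mu(\by_i^k)$ is independent of $i$. Now
$\sum_i\mu(\bx_i^k)=0$ by \eqref{eq:sum}. Also $\sum_i\mu(\by_i^k)=0$,
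because $\lfloor t\rfloor+\lfloor-t\rfloor=-1$ for $t\notin\Z$. Thus
$\mu(\bx_i^k)=\mu(\by_i^k)$.

It follows that $\Theta_i(k)=\sum_{l\neq i}\sigma\big(k(a_i-a_l)\big)$.
Choose $\Omega$ to account for the irrational angles of both $x_i$ and
$y_i$. By (L2) and \eqref{eq:delta}, the sequence
$$
\sum_{\theta\in\Omega}\big(s_\theta(x_i)-s_\theta(y_i)\big)\sigma(k\theta)
$$
is periodic. By Lemma \ref{lem:fourier}, all its coefficients vanish.

\subsubsection{Proof of (iii)}

The $n$ angles $a_i-a_l$ of $y_i$ are irrational and distinct in
$\R/\Z$. By assumption, no two of them are opposite. So each has
signature one at $y_i$, and hence at $x_i$ by (ii). A fixed point has
at most $n$ angles. Therefore $x_i$ has exactly the same angles as
$y_i$, and its $2n$ multipliers are simple and lie on the unit circle.
The two linearized return maps are then conjugate in $\Sp(2n)$. A lift
of a symplectic matrix to the universal covering is determined by its
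mean index, and the mean indices agree by (ii). Thus the linearized
flows are conjugate.

Finally, the numbers $a_i$ are distinct in the $\Q$-vector space
$\R/\Q$. Choose a $\Q$-linear function $\R/\Q\to\Q$ taking distinct
values at them. If this function attains its maximum or its minimum
over $\{a_0,\ldots,a_n\}$ at $a_i$, then $a_j+a_l-2a_i\notin\Q$ for all
$j,l\neq i$. This gives two values of $i$ satisfying the assumption and
completes the proof. \qed

\end{document}
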